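\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{Thm*}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\Khr}{\widetilde{Kh}}
\newcommand{\In}{I^{\natural}}

\title{Long differentials from Khovanov homology to Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that none of the spectral sequences of Ozsv\'ath--Szab\'o, Kronheimer--Mrowka and Dowlin collapses at a page independent of the knot. In each case the length of the differentials can grow linearly with the crossing number, which is the fastest possible rate. The proofs compare the support of the Khovanov homology of twist families with the dimension of their Floer homology.
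\end{abstract}

\maketitle

\section{Introduction}
Ozsv\'ath--Szab\'o \cite{OS} found a spectral sequence from the reduced Khovanov homology \cite{Kh} of a knot $K\subset S^3$ to the Heegaard Floer homology of its branched double cover,
\begin{equation}\label{eq:OS}
E_2=\Khr(K;\F_2)\ \Longrightarrow\ \HF(\Sigma(K);\F_2).
\end{equation}
Kronheimer--Mrowka \cite{KM11} and Dowlin \cite{Dow} later did the same for singular instanton homology and knot Floer homology:
\begin{align}
E_2=\Khr(K;\Q)\ &\Longrightarrow\ \In(K;\Q),\label{eq:KM}\\
E_2=\Khr(K;\Q)\ &\Longrightarrow\ \HFK(K;\Q).\label{eq:D}
\end{align}
We suppress mirror images on the right, since they do not affect dimensions. All three come from a filtration by the homological grading $h$, and $d_r$ raises $h$ by $r$. Their pages are knot invariants \cite{Bal,KM14,BHL,TW}.

The \emph{length} of a spectral sequence is the least $R\ge1$ such that $d_r=0$ for all $r>R$. Write $\ell_{OS}(K)$, $\ell_{KM}(K)$, $\ell_D(K)$ for the lengths of \eqref{eq:OS}, \eqref{eq:KM}, \eqref{eq:D}. For a nontrivial knot, each is at most the crossing number.

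Lower bounds have come from individual examples. Baldwin \cite{Bal} worked out \eqref{eq:OS} for small torus knots such as $T(3,5)$, and Seed \cite{Seed} computed Szab\'o's conjectural model \cite{Sz} of it for many knots. Kronheimer--Mrowka \cite{KM14} showed that \eqref{eq:KM} has a nonzero higher differential for $T(4,5)$, and Lobb--Zentner \cite{LZ} narrowed that differential down to two possibilities; see also \cite{Lobb}. To our knowledge it has remained open, for each of the three, whether one page suffices for all knots. (Manolescu--Marengon \cite{MM} raised the corresponding question for the Lee spectral sequence.) We show that it does not.

\begin{Thm*}
Each of $\ell_{OS}$, $\ell_{KM}$ and $\ell_D$ is unbounded. More precisely, for each of the three spectral sequences and every $r$, there is a knot with $O(r)$ crossings for which the length is at least $r$.
\end{Thm*}

The examples are explicit. In the braid group $B_4$, let $X=\sigma_2\sigma_1\sigma_3\sigma_2$ and let $\Delta=X\sigma_1\sigma_3$ be the half twist. For $n,k\ge1$ and $j\ge0$, let
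\[
C_n(j)=\text{closure of }X^{2n+1}\sigma_1^j,\qquad T_k(j)=\text{closure of }\Delta^{2k}\sigma_1\sigma_2\sigma_3^{1+j}.
\]
Thus $C_n(j)$ is the $(2,4n+2+j)$-cable of $T(2,2n+1)$, and $T_k(0)=T(4,4k+1)$. The theorem follows from the next statement.

\begin{Prop}\label{prop:main}\leavevmode
\begin{enumerate}
\item For $p\ge2$, the pretzel knot $P(-p,p+1,2p+1)$ has $\ell_{OS}\ge p$.
\item There is a constant $c$ such that $\ell_D(C_n(1))\ge2n-c$ for all $n$.
\item For $a\ge3$, at least one of the twelve knots
\[
T_{81a}(0),\quad T_{81a}(2),\quad C_n(1),\quad C_n(4n+1)\qquad(n=16a,24a,36a,54a,81a)
\]
has $\ell_{KM}\ge a$.
\end{enumerate}
\end{Prop}

Our method comes from Ren's proof of a genus bound in $DTS^2$ \cite{Ren}, which builds on Sto\v si\'c \cite{St07,St09} and on \cite{RenLee}. There, the crossings of a twisted link are resolved one at a time to bound the support of its Khovanov homology. A dimension count against the limit of the Lee spectral sequence then shows that the exact triangles split in the relevant degrees and that the spectral sequence collapses there. We run the count against Floer homology instead. The Floer triangles again split, but in a way that short differentials cannot reconcile with the support of Khovanov homology.

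Two earlier observations suggested the examples. Watson \cite{Wat} studied the Khovanov homology of branch sets of surgeries on torus knots, and our pretzel knots are of this kind. Hedden--Ording \cite{HO} found that Khovanov homology and knot Floer homology change behavior at different framings for doubles of $T(2,2n+1)$; see also \cite{LeZ}.

Section~\ref{sec:reduce} explains how dimension counts constrain lengths. In Section~\ref{sec:length} we collect the dimensions, bound the support, and prove Proposition~\ref{prop:main}.

\section{Reduce to dimension counts}\label{sec:reduce}
For a pointed link diagram $D$, let $kh(D)$ be the homology of its reduced Khovanov complex before any global grading shift. We grade it by the height $h$ in the cube of resolutions and by $\delta=q-2h$, so the differential has bidegree $(h,\delta)=(1,-2)$. If $D$ is oriented and has $n_\pm$ positive and negative crossings, then
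\begin{equation}\label{eq:shift}
kh^{h,\delta}(D)=\Khr{}^{\,h-n_-,\ \delta+n_+}(D).
\end{equation}
In particular, a diagram of the unknot has a single generator, in bidegree $(n_-,-n_+)$. At any crossing, the $1$-resolution shifted by $(1,-1)$ is a subcomplex, and the quotient is the $0$-resolution. A positive braid generator $\sigma$ has the identity as its $0$-resolution and the cup-cap tangle $e$ as its $1$-resolution.

In each of the theories \eqref{eq:OS} and \eqref{eq:KM}, a diagram $D$ and some auxiliary choices give a finite-dimensional complex $CF(D)$ that computes the Floer homology. It is a direct sum over the vertices of the cube, and its differential decreases no coordinate. The descending filtration $F^h$ by height has the Khovanov complex as its $E_1$-page. Each face of the cube is a complex of the same kind for the partially resolved diagram. The pages from $E_2$ on depend only on the pointed link, after the shift of $h$ in \eqref{eq:shift}. See \cite{OS,Bal,KM11,KM14,BHL}.

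Let $D(j)$, $j\ge0$, be diagrams that differ only in a twist region $\sigma^j$, with the base point outside that region. Let $U(j)$ be obtained by replacing $\sigma^j$ with $\sigma^{j-1}e$. For $i<j$, projection to a face gives a sequence
\begin{equation}\label{eq:ses}
0\to A(i,j)\to CF(D(j))\to CF(D(i))\to0,
\end{equation}
which is exact on every filtration level and on $E_1$. The kernel $A(i,j)$ is an iterated extension of the complexes $CF(U(m))$, $i<m\le j$, each raised in height by one.

\begin{Ex}\label{ex:P}
Let $D(j)=P(-p,p+1,j)$, with columns $\sigma^{-p}$, $\sigma^{p+1}$, $\sigma^j$. Then $U(m)$ is the closure of $\sigma^{-p}\sigma^{p+1}$ with $m-1$ negative kinks. It is an unknot with $n_-=p+m-1$. So it contributes one generator, in height $p+m$.
\end{Ex}

\begin{Ex}\label{ex:C}
Let $D(j)=C_n(j)$. Then $U(m)$ is an unknot, in which the two strands of the cable are oppositely oriented. Each copy of $X$ has two crossings of each sign, so $n_+=4n+2$ and $n_-=4n+1+m$. So $U(m)$ contributes one generator, in bidegree $(4n+2+m,-4n-3)$. These generators share the same $\delta$ and cannot cancel in Khovanov homology. Hence $E_2(A(1,4n+1))$ has dimension $4n$, with one generator in each bidegree
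\begin{equation}\label{eq:chain}
(h,-4n-3),\qquad 4n+4\le h\le8n+3.
\end{equation}
Since $X\sigma_1=\sigma_3X$ and $X\sigma_3=\sigma_1X$, the knot $C_n(4n+1)$ is also the closure of $\Delta^{2n}X\sigma_1$. Both diagrams are positive with $12n+5$ crossings, so they have the same $kh$.
\end{Ex}

\begin{Ex}\label{ex:T}
Let $D(j)=T_k(j)$. Pulling a turnback through $\Delta^{2k}$ leaves $k$ full twists on the other two strands, so every $U(m)$ is a diagram of $T(2,2k+1)$.
\end{Ex}

For a filtered complex $C$, write $\ell(C)$ for the length of its spectral sequence.

\begin{Lem}\label{lem:alg}
Let $0\to A\to B\to C\to0$ be a sequence of finite-dimensional filtered complexes over a field, exact on each filtration level.
\begin{enumerate}
\item If $H(A)\to H(B)$ is zero and $F^uH(A)\ne0$, then $F^{u-\ell(B)}H(C)\ne0$.
\item If $H(A)\to H(B)$ is injective and $R\ge\ell(C)$, then for all $u,v$,
\[
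\sum_{u\le h\le v}\dim E_\infty^h(B)\ \ge\sum_{u\le h\le v-R}\dim E_\infty^h(A).
\]
\item If $E_2^h(B)\to E_2^h(C)$ is bijective for $h\le v$, then for every $R\ge1$ the map $E_{R+1}^h(B)\to E_{R+1}^h(C)$ is bijective for $h\le v-R$.
\end{enumerate}
\end{Lem}
\begin{proof}
A filtered complex over a field is a direct sum of single generators and pairs $x\mapsto dx$. So its length is at most $R$ exactly when, for all $h$, each boundary in $F^h$ is the boundary of an element of $F^{h-R}$.

(1) Take a cycle $z\in F^uA$ with $[z]\ne0$, and write $z=dw$ with $w\in F^{u-\ell(B)}B$. The image of $w$ in $C$ is a cycle, and the connecting map sends its class to $[z]$.

(2) Suppose that the image of $\zeta\in H(A)$ is represented by a cycle $y\in F^{v+1}B$. The image of $y$ in $C$ is a boundary. Hence there is $w\in F^{v+1-R}B$ with $y-dw\in F^{v+1-R}A$. By injectivity, $y-dw$ represents $\zeta$. Thus for $u\le v$ the kernel of $F^uH(A)\to F^uH(B)/F^{v+1}H(B)$ lies in $F^{v+1-R}H(A)$, which gives the inequality.

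(3) We show by induction that the map on $E_r^h$ is injective for $h\le v$ and bijective for $h\le v-r+1$. Injectivity on $E_{r+1}^h$ follows from injectivity on $E_r^h$ and surjectivity on $E_r^{h-r}$. Surjectivity on $E_{r+1}^h$ follows from surjectivity on $E_r^h$ and injectivity on $E_r^{h+r}$.
\end{proof}

The hypotheses of (1) and (2) can be checked by counting. We always have
\begin{equation}\label{eq:count}
|\dim H(B)-\dim H(C)|\le\dim H(A)\le\dim E_2(A).
\end{equation}
If the two ends agree, then $E_2(A)=E_\infty(A)$. In that case $H(A)\to H(B)$ is injective when $\dim H(B)>\dim H(C)$, and zero when $\dim H(B)<\dim H(C)$.

\section{Lengths of the three spectral sequences}\label{sec:length}

\subsection{Review of the Floer homology groups}
Besides the cube complexes above, we use the following results.
\begin{enumerate}
\item[(a)] Surgery of slope at least $2g-1$ on a positive torus knot of genus $g\ge1$ is an $L$-space, both for $\HF$ \cite{OSrat} and for framed instanton homology \cite{BS}.

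\item[(b)] Suppose $K$ has a positive $L$-space surgery. Then $\HFK(K)$ has one generator for each nonzero term of the Alexander polynomial. If their Alexander gradings are $A_0>A_1>\cdots$, their Maslov gradings are given by
\[
M_0=0,\qquad M_{2i+1}=M_{2i}-2(A_{2i}-A_{2i+1})+1,\qquad M_{2i+2}=M_{2i+1}-1
\]
\cite{OSlens}.

\item[(c)] For every knot, $\dim\In(K)=\dim KHI(K)$, and this is at least the sum of the absolute values of the coefficients of the Alexander polynomial \cite{KM11,KM10}. If $K$ has an instanton $L$-space surgery, it equals the number of nonzero coefficients \cite{LY21}. If $K$ is a $(1,1)$-knot, it is at most $\dim\HFK(K)$ \cite{LY22}.

\item[(d)] The twisted torus knot $T_k(2)$ is a $(1,1)$-knot with a positive $L$-space surgery \cite{Vaf}.

\item[(e)] Every differential in \eqref{eq:D} lowers $\delta$ by $2$. On the limit, $\delta$ agrees with $2(A-M)$ up to an overall sign and shift \cite{Dow}.

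\item[(f)] The instanton cube can be formed from any subset of the crossings, and its edge maps are the maps of the saddle cobordisms, up to sign. Enlarging the subset gives a quasi-isomorphic complex, compatibly with the faces of the smaller cube \cite[Section~6]{KM11}, \cite{KM14}.
\end{enumerate}

\begin{Lem}\label{lem:dim}\leavevmode
\begin{enumerate}
\item $\dim\HF(\Sigma(P(-p,p+1,j)))=p(p+1)-j$ for $p\ge2$ and $0\le j\le2p+1$.
\item $\dim\In(C_n(j))=4n+2+j$ for odd $j\ge1$.
\item $\HFK(C_n(1))$ has dimension at most $4$ for each value of $A-M$.
\item $\dim\In(T_k(0))=6k+1$ and $\dim\In(T_k(2))\le8k+3$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The double cover of the tangle outside the third column is Seifert fibered over a disk, with exceptional fibers of orders $p$ and $p+1$. Filling the column by $e$ gives $S^3$, so up to orientation this cover is the exterior of $T(p,p+1)$. The tangles $\sigma^j$ give consecutive integral surgeries, and $j=0$ gives the reducible one, of slope $p(p+1)$. The link has determinant $|p(p+1)-j|$, so the slope is $p(p+1)-j$. This is at least $p^2-p-1=2g-1$, and (a) applies.

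(2) Put $m=4n+2+j$. The $2m$-surgery on $C_n(j)$ is $S^3_{m/2}(T(2,2n+1))\#\mathbb{RP}^3$ \cite{Gor}. By (a) and the K\"unneth formula, it is an $L$-space in both theories. The Alexander polynomial is
\[
\Big(\sum_{i=0}^{2n}(-1)^it^{2i}\Big)\Big(\sum_{i=0}^{m-1}(-t)^i\Big).
\]
The exponents that occur are the $2n$ numbers $0\le d<4n$ with $d\equiv0,1\pmod4$, all $d$ with $4n\le d<m$, and $2n$ more determined by symmetry. There are $m$ in total, and (c) applies.

(3) For $j=1$, the generators with $A\ge0$ correspond to the exponents $4i$ and $4i+1$, $0\le i\le n$. By (b), the $i$-th pair has $A-M=4n+1-2i$. The symmetry $(A,M)\mapsto(-A,M-2A)$ preserves $A-M$, so each value occurs at most four times.

(4) The Alexander polynomial of $T(4,4k+1)$ is $(1-t)\sum_st^s$, where $s$ runs over the semigroup $\langle4,4k+1\rangle$. The gaps of this semigroup form $3k$ runs, one ending at $4i+3$ for each $0\le i<3k$. So the polynomial has $6k+1$ terms, and (a) and (c) apply.

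The Alexander polynomial of $T_k(2)$ has degree $12k+2$. In the reduced Burau representation, $\Delta^{2k}$ acts by $t^{4k}$ and positive braids have polynomial entries. So this polynomial is congruent to $(1-t)/(1-t^4)$ modulo $t^{4k}$. Half of its first $4k$ coefficients vanish, and by symmetry so do half of its last $4k$. At most $8k+3$ terms remain, and (b), (c) and (d) apply.
\end{proof}

\begin{Lem}\label{lem:rank}
The map $\In(T_k(2))\to\In(T_k(0))$ induced by \eqref{eq:ses} has rank at most $5k+1$.
\end{Lem}
\begin{proof}
We first show that, in the family $T_k$, the number $\dim H(A(s,s+2))$ is the same for all even $s\ge0$. By (f), we may compute it from the square of resolutions of the last two crossings. It is the sum of the dimensions of the kernel and cokernel of
\[
\In(U)\oplus\In(U)\longrightarrow\In(U\sqcup O).
\]
Here $U=T(2,2k+1)$ by Example~\ref{ex:T}, and $O$ is the small circle between the two crossings. The two components of the map are the saddles that split $O$ off the lower and the upper turnback.

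Each saddle is isotopic to the union of a cylinder on $U$ and a disk bounding $O$, joined by a tube along the core of its band. Undo the $s$ extra kinks by an isotopy that fixes $O$ and both cores. This adds $s/2$ full twists to one band, which does not change the isotopy class of the tube. So the rank of the map is independent of $s$, as claimed.

It follows that
\[
\dim\In(T_k(s))\le\dim\In(T_k(0))+\tfrac s2\dim H(A(0,2)).
\]
On the other hand, evaluate the Kauffman bracket at a primitive eighth root of unity $\xi$. There $e^2=0$, so $\sigma^s=\xi^s(1+s\xi^{-2}e)$. Together with (c), this gives
\[
\dim\In(T_k(s))\ge\det T_k(s)\ge s(2k+1)-\det T_k(0).
\]
Letting $s\to\infty$ shows that $\dim H(A(0,2))\ge4k+2$. By exactness and Lemma~\ref{lem:dim}(4), the rank in question is at most
\[
\tfrac12\big((8k+3)+(6k+1)-(4k+2)\big)=5k+1.\qedhere
\]
\end{proof}

\subsection{Calculation of lengths}
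We need one bound on the support of Khovanov homology, which plays the role of the graphical bound in \cite{Ren}. The stabilization it expresses goes back to Sto\v si\'c \cite{St07} and Rozansky \cite{Roz}. We give the proof because the slopes matter. A braid word also stands for its closure.

\begin{Lem}\label{lem:bound}
There is a constant $c_0$ such that, for every $k\ge0$ and every positive word $w$ of length at most $12$ in $B_4$:
\begin{enumerate}
\item the projection $kh^{h,*}(\Delta^{2k}w)\to kh^{h,*}(\Delta^{2k})$ is an isomorphism for $h\le6k-1$;
\item $kh^{h,\delta}(\Delta^{2k}w)=0$ whenever $2h+3\delta<-c_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Resolve the letters of $w$ from right to left. The kernel of the projection of complexes is an iterated extension of the complexes of diagrams $D=\Delta^{2k}w'e_i$, shifted by $(1,-1)$, where $w'$ is an initial segment of $w$.

Pull a turnback of $e_i$ through $\Delta^{2k}$. This gives a diagram $D'$ whose crossings are those of $w'$ and of a two-strand twist $\sigma^{2k}$. Orient the link arbitrarily. In $\Delta^{2k}$, the two strands of the turnback cross each other $2k$ times, always negatively. They cross the other two strands $4k$ times positively and $4k$ times negatively. The remaining crossings keep their signs in $D'$. By \eqref{eq:shift},
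\[
kh^{h,\delta}(D)\cong kh^{h-6k,\ \delta+4k}(D').
\]

The group $kh(D')$ lies in $h\ge0$, and its $\delta$-support is bounded independently of $k$. To see the latter, resolve $w'$ completely, and then resolve $\sigma^{2k}$ one crossing at a time. Each resulting piece is one of finitely many crossingless diagrams with some negative kinks added, and is shifted in $\delta$ by at most $12$. Negative kinks do not change $\delta$.

Hence the homology of the kernel is supported in
\begin{equation}\label{eq:kernel}
h\ge6k+1,\qquad|\delta+4k|\le c_1,
\end{equation}
for an absolute constant $c_1$. This proves (1). On the region \eqref{eq:kernel} we have $2h+3\delta\ge-3c_1$, whatever $k$ is. Since $\Delta^2$ has length $12$, we can continue with the projections $\Delta^{2k}\to\Delta^{2k-2}\to\cdots\to1$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We treat the three spectral sequences in turn.

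\smallskip
\textbf{Case 1}: the branched double cover.

Use \eqref{eq:ses} for the family of Example~\ref{ex:P}, with $(i,j)=(0,2p+1)$, and call its terms $A,B,C$. We have $\dim E_2(A)\le2p+1$. Lemma~\ref{lem:dim}(1) gives $\dim H(C)-\dim H(B)=2p+1$. So \eqref{eq:count} is sharp. All the generators of Example~\ref{ex:P} survive in $H(A)$, and $H(A)\to H(B)$ is zero.

The last generator has height $3p+1$. By Lemma~\ref{lem:alg}(1), $F^{3p+1-\ell(B)}H(C)\ne0$. But the diagram $P(-p,p+1,0)$ has only $2p+1$ crossings, so $F^{2p+2}C=0$. Therefore $\ell(B)\ge p$.

\smallskip
\textbf{Case 2}: knot Floer homology.

Here we use only the $E_1$-page of \eqref{eq:ses}, that is, the exact sequence of Khovanov complexes. For the family $C_n$, with $A=A(1,4n+1)$, it gives
\[
kh^{h,\delta}(C_n(4n+1))\to kh^{h,\delta}(C_n(1))\to E_2^{h+1,\delta-2}(A)\to kh^{h+1,\delta-2}(C_n(4n+1)).
\]
Put $h_1=6n-(c_0+3)/2$. By Example~\ref{ex:C} and Lemma~\ref{lem:bound}(2), the two outer groups vanish on the region
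\[
h<h_1,\qquad\delta\le-4n+1.
\]
By \eqref{eq:chain}, the part of $kh(C_n(1))$ in this region therefore lies on the single diagonal $\delta=-4n-1$. It has one generator for each $h$ with $4n+3\le h<h_1$.

We may assume that $n$ is large enough that $4n+7<h_1$. By (e) and Lemma~\ref{lem:dim}(3), one of the five generators with $4n+3\le h\le4n+7$ does not survive in \eqref{eq:D}. The other end of the differential that removes it lies on an adjacent diagonal $\delta=-4n-1\pm2$, and hence has $h\ge h_1$. Thus
\[
\ell_D(C_n(1))\ge h_1-(4n+7)=2n-(c_0+17)/2.
\]

\smallskip
\textbf{Case 3}: instanton homology.

The differentials of \eqref{eq:KM} are not known to be homogeneous in $\delta$, so the last argument does not apply. Instead we count the surviving classes of low height in two ways.

Let $R$ be the maximum of $\ell_{KM}$ over the twelve knots, so that $E_{R+1}=E_\infty$ for each of them. By Lemma~\ref{lem:bound}(1) and Lemma~\ref{lem:alg}(3), the number
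\[
b_h=\dim E_{R+1}^h(\Delta^{2k}w)
\]
is independent of $k$ and of the word $w$ in Lemma~\ref{lem:bound}, as long as $h\le6k-1-R$.

First take $k=81a$. By the same two lemmas, the projection from $T_k(2)$ to $T_k(0)$ is an isomorphism on $E_\infty^h$ for $h\le6k-1-R$. The rank of a filtered map is at least the rank of its associated graded map. So Lemma~\ref{lem:rank} gives
\begin{equation}\label{eq:upper}
\sum_{h\le486a-1-R}b_h\ \le\ 405a+1.
\end{equation}

Next let $n$ be one of $16a,24a,36a,54a,81a$. Use \eqref{eq:ses} for the family $C_n$ with $(i,j)=(1,4n+1)$, and call its terms $A,B,C$. By Lemma~\ref{lem:dim}(2) and Example~\ref{ex:C},
\[
\dim H(B)-\dim H(C)=4n=\dim E_2(A).
\]
So \eqref{eq:count} is sharp again. This time $H(A)\to H(B)$ is injective, and $E_\infty(A)$ has one generator in each height from $4n+4$ to $8n+3$. Since $C_n(4n+1)$ is the closure of $\Delta^{2n}X\sigma_1$, we have $\dim E_\infty^h(B)=b_h$ for $h\le6n-1-R$. Lemma~\ref{lem:alg}(2) now gives
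\begin{equation}\label{eq:lower}
\sum_{4n+4\le h\le6n-1-R}b_h\ \ge\ 2n-4-2R.
\end{equation}

The five intervals $[4n,6n)$ are disjoint, and the five values of $n$ add up to $211a$. Summing \eqref{eq:lower} and comparing with \eqref{eq:upper}, we get
\[
422a-20-10R\le405a+1.
\]
Hence $R\ge(17a-21)/10$, which is at least $a$ when $a\ge3$.
\end{proof}

\begin{Rmk}
Case 1 uses only the cube structure, the $E_2$-page for unknots, and the fact that the branched covers are $L$-spaces. It therefore gives the same bound for Bloom's spectral sequence to monopole Floer homology \cite{Blo} and for Scaduto's spectral sequence from odd Khovanov homology to framed instanton homology over $\Q$ \cite{Sca}.
\end{Rmk}

\subsection{A question}
Our arguments show that long differentials exist, but they do not determine the exact lengths. In Case 3 they also do not single out the knot.

\begin{Que}
Is $\ell_{KM}(C_n(1))$ unbounded? For each of the three spectral sequences, which $r$ occur as the index of a nonzero differential $d_r$?
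\end{Que}

The first part would have a positive answer if the differentials of \eqref{eq:KM} changed $\delta$ by a bounded amount. Indeed, the count in Case 3 shows that the generators on the diagonal found in Case 2 must support differentials with targets outside that string of generators. Lemma~\ref{lem:bound}(2) leaves no such targets of nearby height within a bounded distance of the diagonal.

\end{document}
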